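\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prob}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GA}{\textup{GA}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\GLIN}{\textup{GLIN}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sv}[1]{\langle #1\rangle}

\title{Not every exponential automorphism is a product of linearizable ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a polynomial automorphism becomes linearizable after composition with a linear map, then it lies in the group $\GLIN_n(\C)$ generated by the linearizable automorphisms. Maubach and Poloni found such shifts for the Nagata map $N$, and for $\exp(D)$ whenever $D$ is locally finite and homogeneous of nonzero degree. We determine all $L\in\GL_3(\C)$ for which $LN$ is linearizable. We then decide, in every dimension, which hypotheses on $D$ are needed for $\exp(D)\in\GLIN_n(\C)$. Homogeneity can be dropped exactly when $n\le2$. Degree zero can be allowed exactly when $n\le 3$, and all maps of Nagata type lie in $\GLIN_n(\C)$ exactly when $n\le3$. The negative answers come from a homomorphism $\GA_n(\C)\to(\C,+)$, for $n\ge3$, which kills the linear maps and is bijective on an explicit unipotent one-parameter group.
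\end{abstract}

\section{Preliminaries}\label{pre}

\subsection{Introduction}

The polynomial automorphisms of the plane are all tame \cite{Jung,Kulk}. In dimension three the Nagata map
\[N=(X-2Y\Delta-Z\Delta^2,\;Y+Z\Delta,\;Z),\qquad \Delta=XZ+Y^2,\]
is not \cite{SU}. Maubach and Poloni \cite{MP} discovered that $N$ is nevertheless \emph{shifted linearizable}: $LN$ is conjugate to a linear map for a suitable linear $L$. They proved two statements.
\begin{enumerate}
\item If $L=(aX,bY,cZ)$ and $ac=b^2$, then $LN$ is linearizable exactly when $bc\ne1$.
\item If $D$ is a locally finite derivation which is homogeneous of nonzero degree for a monomial grading, then $\exp(D)$ is shifted linearizable.
\end{enumerate}
These maps therefore lie in $\GLIN_n(\C)$, the normal closure of $\GL_n(\C)$ in the automorphism group $\GA_n(\C)$. Maubach and Poloni conjectured that $\GLIN_n(k)=\GA_n(k)$ in characteristic other than two.

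Their computation reappears in work of Furter and Kraft \cite[\S15.11]{FK} and of Blanc \cite{Bl} on closed normal subgroups.\footnote{The last proposition in the introduction of the arXiv version of \cite{Bl}, on normal subgroups with surjective Jacobian, is printed without the word ``closed''. It is announced there as a generalisation of a result on closed subgroups. Theorem \ref{C} shows that closedness is needed.} Maubach and Willems \cite{MW} showed that the field $\mathbb F_2$ has to be excluded. Lewis \cite{Le} described the normal closures of many individual maps, and recorded the conjecture as open for $n\geq 3$.

We ask what happens outside the hypotheses of statements 1 and 2. For the first we treat every linear map. Write $L(f)$ for $f\circ L$.

\begin{main}\label{A}
Let $L\in\GL_3(\C)$. Then $LN$ is linearizable if and only if there are $b,c\in\C^*$ and $e\in\C$ such that
\begin{equation}\label{shape}
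L(Z)=cZ,\qquad L(Y)\in bY+\C Z,\qquad L(\Delta)=b^2\Delta+eZ^2,
\end{equation}
and moreover $bc\ne1$, and $e=0$ or $b\ne c^3$.
\end{main}

The resonance $b=c^3$ is invisible for diagonal maps. For instance, $(32X,8Y,2Z)N$ is linearizable, while $(32X+Z,8Y,2Z)N$ is not.

For the second statement we study membership of $\GLIN_n(\C)$, and find the exact range of dimensions in each case.

\begin{main}\label{B}
The group $\GLIN_n(\C)$ contains
\begin{enumerate}
\item[(1)] $\exp(D)$ for every locally finite derivation $D$, if and only if $n\le2$;
\item[(2)] $\exp(D)$ for every locally finite $D$ which is homogeneous, of any degree, for a nontrivial monomial grading, if and only if $n\le3$;
\item[(3)] every map of Nagata type, that is, $\exp(fD)$ with $D$ triangular and $f\in\ker D$, if and only if $n\le3$.
\end{enumerate}
\end{main}

The three ``only if'' parts follow from one construction.

\begin{main}\label{C}
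Let $n\ge3$ and $D=\Theta_X\partial_Y-\Theta_Y\partial_X$, where
\[\Theta=\begin{cases}YZ+\Delta^3+\Delta^4&\text{if }n=3,\\
(Z_1\cdots Z_{n-2}-1)^2X+Y^5+Y^7&\text{if }n\ge4.\end{cases}\]
Then $\Theta D$ is locally nilpotent, and there is a homomorphism of abstract groups $\chi:\GA_n(\C)\to(\C,+)$ which vanishes on $\GLIN_n(\C)$ and satisfies $\chi(\exp(\lambda\Theta D))=\lambda$ for all $\lambda\in\C$.
\end{main}

So $\exp(\Theta D)$ cannot be made linearizable, or even conjugate to a tame map, by any tame shift. This says more than the failure of the conjecture: $\GLIN_n(\C)$ misses a connected algebraic subgroup.

Several ideas are borrowed. Producing homomorphisms from fibrations which are too complicated to interact is the strategy of Blanc, Lamy and Zimmermann \cite{BLZ} for Cremona groups, although we do not use the Sarkisov program. Proposition \ref{key} is modelled on the canonical bundle formula \cite{Kw}, and lemma \ref{sink} is a form of peak reduction (compare \cite{Wi}). The changes of coordinates in section \ref{three} are of a kind familiar from Danielewski hypersurfaces \cite{MJP}.

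Theorem \ref{A} is proved in section \emph{\ref{nagata}: Which shifts linearize Nagata?} The positive half of theorem \ref{B} occupies section \emph{\ref{three}: Exponentials in dimension three}, and theorem \ref{C} occupies section \emph{\ref{outside}: An exponential outside $\GLIN_n(\C)$}. Section \ref{final} returns to the conjectures on generators.

\subsection{Notations and definitions}

Automorphisms act on the polynomial ring $A=\C^{[n]}$. A \emph{monomial grading} is given by weights in $\C$ on the variables, and is nontrivial if some weight is nonzero. A derivation is \emph{triangular} if, for some ordering of the variables, it maps each variable to a polynomial in the preceding ones.

For $n\ge3$ we put $r=n-2$ and
\[R=\C[Z_1,\dots,Z_r],\qquad A=R[X,Y],\qquad K=\operatorname{Frac}R,\]
with $Z=Z_1$ if $n=3$. Let $J(f,g)=f_Xg_Y-f_Yg_X$. We call $(P,Q)$ a \emph{coordinate pair}, and $Q$ a \emph{partner} of $P$, if $K[P,Q]=K[X,Y]$. The partners of $P$ are then the elements of $K^*Q+K[P]$, that is, the $f$ with $J(P,f)\in K^*$.

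A polynomial $P\in A$ is \emph{normalized} if $P(0,0)=0$ in $R$ and its coefficients have no common factor in $R$. Then $P$ is nonconstant in $X,Y$ modulo every prime element of $R$, so $K[P]\cap A=R[P]$. For $f\notin K$, the space $K+Kf$ contains a normalized element, unique up to $\C^*$.

\subsection{Basic results}

We use statement 2 above, and the fact that $\GLIN_n(\C)$ contains all tame maps \cite{MP}. For Jordan decompositions and elementary facts on derivations we refer to \cite{Es,FK}. We also use the following theorems.
\begin{itemize}
\item The automorphism group of $K[X,Y]$ over $K$ is the amalgamated product of its affine and triangular subgroups \cite{Jung,Kulk}.
\item A locally nilpotent $K$-derivation of $K[X,Y]$ has the form $f(P)J(P,\cdot)$, where $P$ belongs to a coordinate pair \cite{Re}.
\item Every algebraic action of $\C^*$ on $\C^3$ is linearizable \cite{KKMR}.
\item Inversion of adjunction \cite{Ka}: let $V_0$ be a smooth divisor in a smooth variety $V$, and $B\ge0$ a $\Q$-divisor having no component in $V_0$. If $(V_0,B|_{V_0})$ is log canonical, then $(V,V_0+B)$ is log canonical near $V_0$.
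\end{itemize}

\begin{lemma}\label{basic}
Let $O$ be a discrete valuation ring with fraction field $K$, and $M$ a polynomial ring in two variables over $O$. Suppose that $P,Q\in M$ generate $M\otimes K$ and have algebraically independent reductions. Then $M=O[P,Q]$.
\end{lemma}

\begin{proof}
A polynomial in $P,Q$ over $O$ with a unit coefficient has nonzero reduction. So a polynomial in $P,Q$ with a coefficient outside $O$ is not in $M$.
\end{proof}

\section{Which shifts linearize Nagata?}\label{nagata}

\subsection{Growth of degrees}

\begin{lemma}\label{growth}
If $L$ is not of the form \eqref{shape}, then the iterates of $LN$ have unbounded degree. In particular $LN$ is not linearizable.
\end{lemma}

\begin{proof}
Write $L(Z)=a_2X+a_1Y+a_0Z$ and
\[L(\Delta)=s\Delta+c_4X^2+c_3XY+c_2Y^2+c_1YZ+c_0Z^2.\]
Let $i$ be maximal with $a_i\ne0$. Let $j\ge1$ be maximal with $c_j\neq0$, and put $j=0$ if there is no such index. Modulo $L(Z)$ we have $L(\Delta)\equiv L(Y)^2$. This excludes $(i,j)=(1,0)$, for then $s\neq0$ and $L(\Delta)$ would reduce to the nonsquare $sXZ+c'Z^2$. It also shows that $L(Y)\in bY+\C Z$ with $b^2=s$ when $i=0$ and $j\le1$. Hence $(i,j)=(0,0)$ is the form \eqref{shape}. We are left with $i+j\ge2$ or $(i,j)=(0,1)$.

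For an automorphism $(x,y,z)$ put $\zeta=\deg z>0$ and $\eta=\deg(xz+y^2)>0$. Call it admissible if $\deg y<\zeta+\eta$ and $\deg x<\zeta+2\eta$. The identity is admissible. If $(x,y,z)$ is admissible, then the components of $N(x,y,z)$ have degrees $\zeta+2\eta$, $\zeta+\eta$, $\zeta$, and the value of $\Delta$ is unchanged. For $(x_1,y_1,z_1)=LN(x,y,z)$ this gives
\[\zeta_1=\zeta+i\eta,\qquad \eta_1=2\zeta+j\eta\quad\text{if } j\ge1.\]
If $i+j\ge2$, then $\zeta_1+\eta_1>\zeta+2\eta\ge\deg x_1,\deg y_1$. If $(i,j)=(0,1)$, then $\deg y_1\le\zeta+\eta<\zeta_1+\eta_1$ and $\deg x_1\le\zeta+2\eta<\zeta_1+2\eta_1$. So all iterates are admissible. Either $\zeta$ increases at every step or $\eta$ does.
\end{proof}

\subsection{The remaining linear maps}

\begin{proof}[Proof of theorem \ref{A}]
By lemma \ref{growth} we may assume \eqref{shape}. The map $LN$ acts on $A$ by $\Phi=\exp(\Delta\delta)\circ L$, where $\delta=Z\partial_Y-2Y\partial_X$. Evaluating on $Z,\Delta,Y$ gives $L\delta L^{-1}=(c/b)\delta$. On $V=\C\Delta+\C Z^2$ put $\rho=(c/b)L$, so that
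\[\rho(\Delta)=bc\,\Delta+(ec/b)Z^2,\qquad \rho(Z^2)=(c^3/b)Z^2.\]
The conditions on $b,c,e$ in the theorem say precisely that $\Delta\in(\rho-1)V$. If $\Delta=\rho(g)-g$, then
\[\exp(g\delta)\,\Phi\,\exp(-g\delta)=\exp\big((\Delta+g-\rho(g))\delta\big)L=L.\]

Conversely, suppose that $\Phi$ is linearizable and $\Delta\notin(\rho-1)V$. As $\Phi$ fixes the origin, it is conjugate to its linear part $L$.

Suppose first that $L$ is diagonalizable. Then $b^{-1}\Phi-1$ is semisimple on $(\C Y+ZV+\C Z)/\C Z$. It sends $Y$ to $Z\Delta$, and acts on the stable subspace $ZV$ through $\rho-1$. Semisimplicity forces $\Delta\in(\rho-1)V$, a contradiction.

Otherwise two of the eigenvalues $b^2/c,b,c$ of $L$ coincide, so $b=\pm c$. Since $bc=1$ or $b=c^3$, we get $bc=1$ and $b^4=c^4=1$. Therefore $\Phi^4$ fixes $Z$, sends $\Delta$ to $\Delta+e'Z^2$, and sends $Y$ to $Y+Zf$, where $f=4\Delta+\nu Z^2+\mu$ and $e',\nu,\mu\in\C$. The ideal of its fixed scheme is $\mathfrak p=(Zf,\;e'Z-2Yf)$. It is prime because $\Phi^4$ is linearizable. Modulo $Z$ it is generated by $Y(4Y^2+\mu)$, so $f\notin\mathfrak p$. Thus $Z\in\mathfrak p$ and $\mathfrak p=(Z,Y(4Y^2+\mu))$, which is not prime.
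\end{proof}

\section{Exponentials in dimension three}\label{three}

In this section $R=\C[Z]$, and $W$ is an auxiliary variable. Given $0\ne p\in R$ and $q,f\in R[W]$, put
\[P=pX+q(Y),\qquad u(p,q,f)=\exp\big(f(P)J(P,\cdot)\big).\]
This is the $R$-automorphism which fixes $P$ and sends $Y$ to $Y+pf(P)$. It is additive in $f$. Our aim is the following.

\begin{proposition}\label{ntype}
Every $u(p,q,f)$ lies in $\GLIN_3(\C)$.
\end{proposition}

We shall shift $u(p,q,f)$ by a translation, and recognise the result as the shift of a similar map in other coordinates. Repeating this makes $P$ homogeneous.

\subsection{Changing the polynomial $q$}

Let $F\in R[W]$ satisfy $F'=f$ and $F(0)=0$. For $s\in\C^*$ put
\[F_s=s\,\frac{c\,\partial_W}{e^{c\,\partial_W}-1}\,F\in R[W],\qquad c=p/s.\]
Then $F_s$ depends $R$-linearly on $f$, and
\[F_s(W+p/s)-F_s(W)=pf(W),\qquad F_s\equiv sF \pmod p.\]
For $g\in R[W]$ define
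\[V=Y-F_s(P),\qquad \tilde P=P+g(V),\qquad \tilde Y=V+F_s(\tilde P).\]
Put $M=R[P,Y]=R[\tilde P,\tilde Y]$ and $\mathfrak a=(p,P-q(Y))\subset M$. Then $M/\mathfrak a=(R/p)[Y]$ and $A=M[\mathfrak a/p]$.

\begin{lemma}\label{slide}
Suppose that $\tilde Y$ generates $M/\mathfrak a$ over $R/p$. Choose $\tilde q\in R[W]$ with $\tilde P\equiv\tilde q(\tilde Y)$ modulo $\mathfrak a$. Then $u(p,q,f)\in\GLIN_3(\C)$ if and only if $u(p,\tilde q,f)\in\GLIN_3(\C)$.
\end{lemma}

\begin{proof}
A surjective endomorphism of the Noetherian ring $(R/p)[Y]$ is injective, so $\mathfrak a=(p,\tilde P-\tilde q(\tilde Y))$. Hence $A=R[\tilde X,\tilde Y]$ with $\tilde X=(\tilde P-\tilde q(\tilde Y))/p$.

Let $\tau$ be the translation $X\mapsto X+1/s$. The automorphism $u(p,q,f)\circ\tau$ sends $(P,Y)$ to $(P+p/s,Y+pf(P))$. It fixes $V$, so it sends $(\tilde P,\tilde Y)$ to $(\tilde P+p/s,\tilde Y+pf(\tilde P))$. It is therefore conjugate to $u(p,\tilde q,f)\circ\tau$. Finally $\tau\in\GLIN_3(\C)$.
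\end{proof}

\begin{proof}[Proof of proposition \ref{ntype}]
If $p$ is constant, the map is tame. Otherwise, by B\'ezout's identity and additivity in $f$, we may assume that $p=p_1p_2$, where $p_1=(Z-z)^e$ is prime to $p_2$ and $p_2$ divides $f$.

Take $s=1$, $g\equiv0\pmod{p_1}$ and $g\equiv-q\pmod{p_2}$. Since $p_2$ divides $F_s$, in $M/\mathfrak a$ we have $\tilde Y=Y$ and $\tilde P\equiv0\pmod{p_2}$. So lemma \ref{slide} applies with $\tilde q=p_2\hat q$ for some $\hat q$. Now
\[u(p,p_2\hat q,f)=u\big(p_1,\hat q,p_2f(p_2W)\big).\]
After translating $Z$ we may therefore assume $p=Z^e$.

Suppose that $q\equiv q_0+Z^jq_1\pmod{Z^{j+1}}$, with $q_0,q_1\in\C[W]$ and $1\le j<e$. Let $\bar F$ be $F$ modulo $Z$, and put $h_s=Y-s\bar F(q_0(Y))$. Take $g=Z^jg_0$ with $g_0\in\C[W]$. Modulo $(\mathfrak a,Z^{j+1})$ we find
\[\tilde P\equiv q(Y)+Z^jg_0(h_s),\qquad \tilde Y\equiv Y+Z^js\bar F'(q_0)g_0(h_s).\]
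Thus $\tilde Y-Y$ is nilpotent in $M/\mathfrak a$, so lemma \ref{slide} applies, with
\[\tilde q(Y)\equiv q(Y)+Z^jg_0(h_s)h_s'\pmod{Z^{j+1}}.\]
We can therefore add to $q_1$ any scalar multiple of $(h_s^k)'$, for any $k\geq1$ and $s\ne0$. Since $h_s^k$ is a polynomial in $s$ with value $Y^k$ at $s=0$, the monomial $Y^k$ is a linear combination of the $h_s^k$ with $s\ne0$. So finitely many steps give $q_1=0$.

By induction on $j$ we reach $q\equiv q_0\pmod{Z^e}$, and conjugation by an elementary map gives $q=q_0$. Give $X,Y,Z$ the weights $-e,0,1$. Then $Z^iP^kJ(P,\cdot)$ is homogeneous of degree $e+i\ne0$, so its exponential is shifted linearizable by \cite{MP}. Additivity in $f$ finishes the proof.
\end{proof}

\subsection{Triangular derivations and derivations of degree zero}

\begin{proof}[Proof of the ``if'' parts of theorem \ref{B}]
For $n\le2$ all automorphisms are tame. Let $n=3$.

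(3) Let $D(Z)\in\C$, $D(Y)\in\C[Z]$ and $D(X)\in\C[Y,Z]$. If $D(Z)\neq0$, a triangular change of coordinates turns $D$ into a constant multiple of $\partial_Z$, and $\exp(fD)$ is tame. If $D(Z)=D(Y)=0$, it is elementary. Otherwise $D\in R\cdot J(P,\cdot)$ for a normalized $P=pX+q(Y)$ with $p\neq 0$. Then $\ker D=R[P]$, and proposition \ref{ntype} applies.

(2) By \cite{MP} we may assume that the degree is zero. This is a system of linear conditions over $\Q$ on the weights, so we may take integer weights. The semisimple and nilpotent parts of $D$ commute and have degree zero. The exponential of the first lies in an algebraic torus. A torus is generated by copies of $\C^*$, so it lies in $\GLIN_3(\C)$ by \cite{KKMR}. We may thus assume that $D\neq0$ is locally nilpotent. Up to sign and order of the weights there are three cases.

\emph{All weights are nonnegative.} The degree zero part $A_0$ is a polynomial ring in at most two variables. After composition with a graded tame map, $\exp(D)$ is the identity on $A_0$. It is then block triangular, with diagonal blocks in $\GL_k(A_0)$, where $k=1$ or $A_0$ is Euclidean. So it is tame.

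\emph{The weights of $X,Y,Z$ have signs $+,0,-$.} Then $D(X)\in XA$ and $D(Z)\in ZA$. Hence $D(X)=D(Z)=0$, and $\exp(D)$ is elementary.

\emph{The weights satisfy $\deg X\ge\deg Y>0>\deg Z$.} Again $D(Z)=0$. By \cite{Re} we have $D=f(P)J(P,\cdot)$ with $P$ normalized. Since $P_X,P_Y$ have no common factor in $R$, we have $f\in R[W]$. By uniqueness, $P$ is homogeneous. Normalizing a suitable homogeneous component of a partner of $P$, we obtain a homogeneous normalized partner $Q$, with $J(P,Q)\in\C^*Z^e$.

Evaluation at $(0,0,1)$ shows that one of $P,Q$, say $S$, contains a monomial $Z^iY$. Since $S$ is nonconstant modulo $Z$, its weight is at least $\deg Y$. So $i=0$, and $S$ is a nonzero linear form modulo $Z$.

Choose $S'\in A$ with $J(S,S')\in\C^*Z^k$ and $k$ minimal. If $k>0$, then $S'\equiv\varphi(S)$ modulo $Z$ for some $\varphi\in\C[W]$, and $(S'-\varphi(S))/Z$ contradicts minimality. So $k=0$, and lemma \ref{basic}, applied at each prime of $R$, gives $A=R[S',S]$. If $S=P$, then $\exp(D)$ is elementary in these coordinates. If $S=Q$, then $P=pS'+q(S)$, and proposition \ref{ntype} applies.
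\end{proof}

\section{An exponential outside $\GLIN_n(\C)$}\label{outside}

Put $G=\GA_n(\C)$, and let $G_R$ be the stabilizer of the subring $R$. We first define a character on a subgroup $H\subset G_R$. We then extend it to $G$ by a sum over the cosets of $H$, as in the transfer. The index is infinite, and the main work is to show that only finitely many terms are nonzero.

\subsection{Three rings and a tree}

We treat both cases of theorem \ref{C} together, with the following notation.
\[\begin{array}{c|cccc}
&Z&T&U&q(W)\\ \hline
n=3&Z_1&XZ+Y^2&ZY&W^3+W^4\\
n\ge4&Z_1\cdots Z_r-1&Y&Z^2X&W^5+W^7
\end{array}\]
Then $\Theta=U+q(T)$, and $(\Theta,T)$ is a coordinate pair with $J(\Theta,T)=\pm Z^2$. So $D=J(\Theta,\cdot)$ and $\Theta D$ are locally nilpotent. The map $u_\lambda=\exp(\lambda\Theta D)$ fixes $R[\Theta]$ and sends $T$ to $T\pm\lambda Z^2\Theta$.

Let $O=R_{(Z)}$, with residue field $\kappa$, and consider
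\[M_0=O[\Theta,T]=O[U,T]\ \subset\ M_1=O[U/Z,T]=O[ZX,Y]\ \subset\ M_2=O[X,Y].\]
Let $v_i$ be the $Z$-adic valuation of $M_i$. Write $M_0/ZM_0=\kappa[\theta,t]$, where $\theta=\bar\Theta$ and $t=\bar T$. The natural map $\pi:\kappa[\theta,t]\to\kappa[X,Y]$ has kernel $(\theta-q(t))$. It sends $t$ to $Y^2$, respectively $Y$. It sends $\theta$ to a polynomial $\vartheta(Y)$ of degree $d=8$, respectively $d=7$.

For a coordinate pair $(P,Q)$, call $\sv P=K+KP$ a \emph{line} and $\sv{P,Q}=K+KP+KQ$ a \emph{plane}. Join each line to the planes containing it. This graph is the Bass--Serre tree of the Jung--van der Kulk amalgam, and $G_R$ acts on it.

\begin{definition}
A line $\sv P$, with $P$ normalized, is \emph{inner} if $P\in M_0$ and $t$ does not divide the top homogeneous form of $\bar P\in\kappa[\theta,t]$. A plane is inner if it contains an inner line. All other vertices are \emph{outer}. An edge joining an outer line to an inner plane is a \emph{boundary edge}, and its plane is a \emph{gate}.
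\end{definition}

Every edge between an inner and an outer vertex is a boundary edge. The line $\sv\Theta$ is inner and $\sv T$ is outer, so $\sv{\Theta,T}$ is a gate.

\begin{lemma}\label{gate}
Let $(P,Q)$ be a coordinate pair of normalized polynomials, with $\sv P$ inner and $\sv Q$ outer. Then $M_0=O[P,Q]$, both $\bar P$ and $\bar Q$ have degree one, and $\bar Q\in\kappa[t]$.
\end{lemma}

\begin{proof}
We use the following remark. Suppose that two nonconstant elements of $\kappa[\theta,t]$, not both of degree one, have Jacobian in $\kappa$. Then their top forms have Jacobian zero, and so have the same irreducible factors.

Suppose $Q\notin M_0$, and take $i>0$ with $Q_1=Z^iQ\in M_0\setminus ZM_0$. Then $\pi(\bar Q_1)=0$, whereas $\pi(\bar P)$ is nonconstant. So $\bar P,\bar Q_1$ are algebraically independent, and they generate $\kappa[\theta,t]$ by lemma \ref{basic}. But $\theta-q(t)$ divides $\bar Q_1$. By the remark, $t$ divides the top form of $\bar P$, a contradiction.

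Thus $Q\in M_0$, and $t$ divides the top form of the nonconstant polynomial $\bar Q$. By lemma \ref{basic}, either $\bar P,\bar Q$ are dependent or they generate $\kappa[\theta,t]$. In both cases their Jacobian is in $\kappa$, so by the remark both have degree one. They are then independent, and lemma \ref{basic} applies.
\end{proof}

\subsection{The group $H$ and its character}

Put $\Lambda=O+O\Theta+OT+ZM_0$. Let $H$ be the group of all $g\in G_R$ which preserve $ZR$, $M_0$ and $\Lambda$. It contains $u_\lambda$.

For a plane $\Pi$, let $j(\Pi)\in R$ be a greatest common divisor of the $J(f,f')$ with $f,f'\in\Pi\cap A$.

\begin{lemma}\label{cosets}
Let $\gamma\in G_R$, and suppose that $\gamma\Pi$ is a gate. Then $\gamma^{-1}(Z)^2$ divides $j(\Pi)$, and the coset $H\gamma$ is determined by $\Pi$ and the ideal $\gamma^{-1}(ZR)$. In particular, each $\Pi$ gives only finitely many such cosets.
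\end{lemma}

\begin{proof}
Let $\Pi'=\sv{P,Q}$ be a gate, as in lemma \ref{gate}. The images of $1,Q,P$ in $\kappa[Y]$ have distinct degrees, so $\Pi'\cap M_2=O+OP+OQ$. Hence $Z^2$ divides $j(\Pi')$, and
\[M_0=O[\Pi'\cap M_2],\qquad \Lambda=(\Pi'\cap M_2)+ZM_0.\]
So an element of $G_R$ which preserves $ZR$ and maps a gate to a gate lies in $H$. Finally, $j(\gamma\Pi)=\gamma(j(\Pi))$ up to $\C^*$.
\end{proof}

\begin{lemma}\label{H}
Every $g\in H$ permutes the $Z_i$ up to scalars, and preserves the set of inner vertices. There are $b=\pm1$ and $p_g\in(R/Z)[Y]$ such that
\[g(Y)\equiv bY,\qquad g(X)\equiv b(X+p_g)\pmod{ZA}.\]
\end{lemma}

\begin{proof}
We have $g(Z)=\lambda Z$ with $\lambda\in\C^*$. If $n\ge4$, then $\prod g(Z_i)=\lambda\prod Z_i+1-\lambda$ is reducible. So $\lambda=1$, and $g$ permutes the $Z_i$ up to scalars.

The map $g$ acts semilinearly on $\kappa[\theta,t]$, and preserves degrees and $\ker\pi$. Thus $g(t)=\alpha t+\beta$ and
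\[g(\theta)-q(\alpha t+\beta)=\alpha^{\deg q}(\theta-q(t)),\qquad \deg g(\theta)=1.\]
In particular $g$ preserves the inner vertices.

If $n\ge4$, the coefficients of $t^6$ and $t^5$ give $\beta=0$ and $\alpha=\pm1$. So $g(t)=bt$, $g(\theta)=b\theta$ and $g(Y)\equiv bY$, with $b=\alpha$.

If $n=3$, then $\alpha Y^2+\beta$ is the square of the reduction of $g(Y)$, so $\beta=0$. The coefficient of $t^3$ gives $\alpha=1$. Thus $g$ fixes $t$ and $\theta$, and $g(Y)\equiv bY$ with $b=\pm1$. From $g(U)-U\in ZM_0$ we get $\lambda g(Y)-Y\in M_0$. So $(\lambda b-1)Y\in\kappa[Y^2]$, and $\lambda=b$.

In both cases $\lambda^2=1$, and the Jacobian of $(g\Theta,gT)$ with respect to $(\Theta,T)$ is $1$ modulo $Z$. That Jacobian equals $\lambda^2J(gX,gY)$. Hence $J(gX,gY)\equiv1$, which gives the formula for $g(X)$.
\end{proof}

The ring $R/Z$ is $\C$ or a ring of Laurent polynomials. Its constant term functional is invariant under all $\C$-algebra automorphisms, as these permute the monomials up to scalars. Let $\chi_0(g)$ be $-1/d$ times the constant term of the coefficient of $Y^{2d-1}$ in $p_g$.

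We have $p_{gh}=p_g+b\,g(p_h)$, where $b$ is the sign of $g$. Since $2d-1$ is odd, $\chi_0:H\to\C$ is a homomorphism. Modulo $Z$ we have $D\equiv-\vartheta'\partial_X$. So $p_{u_\lambda}=-\lambda\vartheta\vartheta'$, and
\[\chi_0(u_\lambda)=\lambda.\]

\begin{lemma}\label{edge}
If $g\in H$ fixes a boundary edge, then $\chi_0(g)=0$.
\end{lemma}

\begin{proof}
Let the edge be $\ell=\sv Q\subset\Pi=\sv{P,Q}$, as in lemma \ref{gate}. We first show that $g$ is locally finite. It is so on $R$ by lemma \ref{H}. We have $\ell\cap A=R+RQ$, so $g(Q)\in\C^*Q+R$. The map $f\mapsto J(f,Q)$ embeds $(\Pi\cap A)/(\ell\cap A)$ in $R$, and commutes with $g$ up to a scalar. Hence $g$ is locally finite on $\Pi\cap A$, and on the algebra this generates. Every nonzero $f\in A$ divides a nonzero element of that algebra. So the degrees of the $g^k(f)$ are bounded.

Let $g=g_sg_u$ be the Jordan decomposition. Both factors preserve every $g$-stable subspace of $A$. Applying this to $R$, $ZR$, $M_0\cap A$, $\Lambda\cap A$, $\ell\cap A$ and $\Pi\cap A$, we see that they lie in $H$ and fix the edge.

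The number $\chi_0(g_s^{2k})=2k\chi_0(g_s)$ is the value of a fixed linear functional on $g_s^{2k}(X)$. As a function of $k$ it is thus a linear combination of geometric sequences. So $\chi_0(g_s)=0$.

The map $g_u$ is both unipotent and semisimple on $R$. So $g_u=\exp(E)$ for a locally nilpotent $R$-derivation $E$, with $E(Q)\in K$ and $E(P)\in K+KQ$. Therefore $E=J(h,\cdot)$, where $h=c_1Q+c_2Q^2+c_3P$ and $c_i\in K$. As $h_X,h_Y\in A$ and $h(0,0)=0$, we have $h\in A$. The images of $Q,Q^2,P$ in $\kappa[Y]$ have distinct degrees, at most $d$. So all $c_i$ lie in $O$, and $h$ reduces to a polynomial in $Y$ of degree at most $d$. Hence $\deg p_{g_u}<d$ and $\chi_0(g_u)=0$.
\end{proof}

\subsection{The vertex attached to a polynomial}

Let $F\in K[X,Y]\setminus K$, and let $\varepsilon$ be the edge $\sv P\subset\Pi=\sv{P,Q}$. Let $\deg_\Pi F$ be the total degree of $F$ in $P,Q$. Let $\mu_\varepsilon$ be the multiplicity of $P$ in the top form of $F$, and put
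\[\nu_\varepsilon=\deg_\Pi F-\mu_\varepsilon,\qquad \beta_\varepsilon(F)=\mu_\varepsilon-\nu_\varepsilon.\]
Then $\beta_\varepsilon(FF')=\beta_\varepsilon(F)+\beta_\varepsilon(F')$. Orient $\varepsilon$ towards the line if $\beta_\varepsilon(F)>0$, and towards the plane otherwise.

\begin{lemma}\label{sink}
There is a unique vertex $\sigma(F)$ towards which all edges point. For $\gamma\in G_R$ we have $\sigma(\gamma F)=\gamma\sigma(F)$.
\end{lemma}

\begin{proof}
Let $\varepsilon\ne\varepsilon'$ be edges at $\sv P$. Their planes are $\sv{P,Q}$ and $\sv{P,Q-\varphi(P)}$, with $\deg\varphi\ge2$. Factor $F=c(P)\prod(Q-\rho_i)$ over an algebraic closure of $K(P)$, to which we extend the degree in $P$. Then $\nu_\varepsilon$ is the number of $\rho_i$ of degree at most one, and $\mu_\varepsilon$ is the sum of $\deg c$ and the degrees of the other $\rho_i$. For $\varepsilon'$ one replaces $\rho_i$ by $\rho_i-\varphi$. Consequently
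\begin{equation}\label{two}
\mu_{\varepsilon'}\ge2\nu_\varepsilon,\qquad \mu_\varepsilon\ge2\nu_{\varepsilon'}.
\end{equation}
If both edges pointed away from the line, all four numbers would vanish, which is impossible. At a plane, at most one linear factor of the top form has multiplicity more than half the degree. So every vertex has at most one outgoing edge.

Along a directed path $\Pi\to\ell\to\Pi'$ with edges $\varepsilon,\varepsilon'$, \eqref{two} gives
\[\deg_{\Pi'}F\le2\nu_{\varepsilon'}\le\mu_\varepsilon\le\deg_\Pi F.\]
If the path continues, then $\mu_{\varepsilon'}<\nu_{\varepsilon'}$ and the first inequality is strict. So directed paths are finite, and some vertex has no outgoing edge. By induction on the distance, all edges point towards it. The construction is equivariant.
\end{proof}

\begin{definition}
Let $(P,Q)$ be a coordinate pair. For rational $w\ge1$ give $P,Q$ the weights $1,w$. Let $F_w(P,Q)$ be the top form of $F$, and write its weight as $m(1+w)$. We say that $F$ is \emph{balanced}, with constant $m>0$, if for some $w$ the polynomial $F_w(1,W)$ has degree at least $m$ and no root of multiplicity more than $m$.

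We say that $F$ is \emph{steep}, with constant $m$, if $F=c(P)Q^m+(\text{lower powers of }Q)$ and $\deg c>m\ge1$.

Finally, $F$ is \emph{deep} if it is balanced or steep for some pair $(P,Q)$ with $\sv P$ inner. In the first case it is \emph{deeply balanced}.
\end{definition}

In both cases $\deg_QF\le2m$, and we may take $P$ normalized. Put $F_0=XYZ_1\cdots Z_r$. Call $F\in A\setminus\{0\}$ \emph{proper} if it is divisible by $gF_0$ for some $g\in G$. A proper polynomial has $n$ algebraically independent factors, so it lies in no $K[P]$ with $\sv P$ a line.

\begin{lemma}\label{deep}
Let $F,F_1,F_2$ be proper.
\begin{enumerate}
\item[(1)] If $\sigma(F)$ is inner, then $F$ is deep.
\item[(2)] Suppose that a boundary edge $\varepsilon$, with gate $\Pi$, lies between $\sigma(F_1)$ and $\sigma(F_2)$. Then $F_3=F_1^{|\beta_\varepsilon(F_2)|}F_2^{|\beta_\varepsilon(F_1)|}$ is deeply balanced, with constant $\frac12\deg_\Pi F_3$.
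\end{enumerate}
\end{lemma}

\begin{proof}
A linear factor of a binary form with multiplicity more than half the degree is unique, hence defined over $K$. So if $\sigma(F)$ is a plane, then $F$ is balanced with $w=1$ for every pair spanning it. This proves (1) for planes. In (2), one of the $\beta_\varepsilon(F_i)$ is positive and the other is not. Hence $F_3$ is proper and $\beta_\varepsilon(F_3)=0$. Then $\sigma(F_3)=\Pi$, which proves (2).

Now let $\sigma(F)=\sv P$, and assume that $F$ is not steep for $(P,Q)$. For every partner $Q$, all monomials $P^iQ^j$ of the top form for $w=1$ have $i>j$. For large $w$, the form $F_w$ is a monomial with $i\le j$. So for some rational $w>1$, the face of the Newton polygon given by $F_w$ contains a point $(m,m)$.

Then $F_w(1,W)$ has degree in $[m,2m)$, and vanishes at $0$ to order at most $m$. Suppose that it has a root $\rho\ne0$ of multiplicity more than $m$. This root is unique, so $\rho\in K$. Also $w\in\Z$, since otherwise a nontrivial root of unity permutes the roots. Replace $Q$ by $Q-\rho P^w$. Now all monomials of $F_w$ have $i<j$, and we can repeat the argument with a weight in $(1,w)$. Repetition occurs only at integer weights, so the process stops, and $F$ is balanced.
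\end{proof}

\subsection{An inequality for deep polynomials}

A \emph{divisorial valuation} of a function field over $\C$ is a valuation $v=c\ord_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a normal model. For a rational form $\eta$ of top degree put $v(\eta)=c(1+\ord_E\eta)$. We recall some standard facts (compare \cite[\S\S2.3, 5.2]{KM}).
\begin{itemize}
\item The restriction of $v$ to a subfield containing $\C$ is trivial or divisorial. An extension of $v$ to a finite field extension is divisorial, and gives the same value $v(\eta)$.
\item One has $v(df_1\wedge\dots\wedge df_k)\ge\sum v(f_i)$. Using a uniformizer and a transcendence basis of the residue field, one can write $\eta=h\bigwedge df_i/f_i$ with $v(h)=v(\eta)$.
\end{itemize}
For a top form of a subfield on which $v$ is nontrivial, $v(\eta)$ refers to the restriction of $v$. If the subfield has transcendence degree one less, these facts give
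\begin{equation}\label{wedge}
v(\eta\wedge df)\ge v(\eta)+v(f).
\end{equation}
Put $\omega_K=dZ_1\wedge\dots\wedge dZ_r$ and $\omega=\omega_K\wedge dX\wedge dY$. If $v$ is monomial in $P,Q$ over its restriction to $K$, then
\[v(\omega_K\wedge dP\wedge dQ)=v(\omega_K)+v(P)+v(Q),\]
where $v(\omega_K)$ is read as $0$ if $v$ is trivial on $K$.

Call a divisorial valuation of $K(X,Y)$ \emph{negative} if $v\le0$ on $A\setminus\{0\}$. For such $v$ we have
\begin{equation}\label{base}
v(\omega_K)\ge\sum v(Z_i)=v(Z),
\end{equation}
and $v(Z)<0$ unless $v$ is trivial on $K$. The goal of this subsection is the following estimate.

\begin{proposition}\label{key}
Let $F\in A$ be deep with constant $m$. If $v$ is negative and nontrivial on $K$, then $v(F)<m\,v(\omega)$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{pole}
Let $(P,Q)$ be a coordinate pair with $\sv P$ inner, and let $0\ne F\in A$. Then $v_0(F)\ge-\frac38\deg_QF$.
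\end{lemma}

\begin{proof}
Take $P$ normalized and put $k=\deg_QF$. For $i=0,1$ we can write $M_i=O[x,y]$ and $M_{i+1}=O[x/Z,y]$. In this proof bars denote reduction in $M_i$. Let $d_i$ be the degree of $\bar P(0,y)$. Since $\sv P$ is inner, we have $d_0\ge4$ and $d_1\ge8$ if $n=3$, and $d_0,d_1\ge7$ if $n\geq 4$.

Put $f=Z^{-v_i(F)}F$, and let $e$ be the order of $\bar f$ along $x=0$. The coefficient of $x^e$ in $f$ shows that $v_{i+1}(f)\le e$. If $e>0$, then $\bar P$ and $\bar f$ are algebraically independent, so $v_i$ has residue field $\kappa(\bar P,\bar f)$ on $K(P,f)$. Apply the fundamental inequality for extensions of valuations, first to $v_i$ and then to $\ord_x$:
\[k=[K(P,Q):K(P,f)]\ge[\kappa(x,y):\kappa(\bar P,\bar f)]\ge e\,d_i.\]
In all cases, therefore, $v_{i+1}(F)-v_i(F)\le k/d_i$. We conclude from $v_2(F)\ge0$ and $1/d_0+1/d_1\le3/8$.
\end{proof}

\begin{lemma}\label{lc}
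Let $F$ be balanced with constant $m$. There are $I\in K^*$ and an integer $s\ge1$ such that every divisorial valuation $v$ of $K(X,Y)$ which is nontrivial on $K$ satisfies
\[v(F)-m\big(v(\omega)-v(\omega_K)\big)\le v(I)/s.\]
\end{lemma}

\begin{proof}
Replacing $F$ by a power, we assume $m\in\Z$. Let $F$ be balanced for $(P,Q)$ and $w$. Since $J(P,Q)\in K^*$ can be absorbed in $I$, we may replace $\omega$ by $\omega'=\omega_K\wedge dP\wedge dQ$.

Write $F_w(1,W)=c\prod_{i=1}^l(W-\rho_i)$, where $m\le l\le2m$. Add $2m-l$ copies of $\infty$ to the list of roots. No point occurs more than $m$ times, so the list splits into $m$ pairs of distinct points. Put
\[I_0=c\prod(\rho-\rho'),\]
the product being over the pairs of finite points. Let $s$ be the degree of the splitting field over $K$, and $I$ the norm of $I_0$. By averaging over the Galois group, it suffices to prove the bound $v(I_0)$ for every extension of $v$. So in the rest of the proof we let $K$ be the splitting field, and we fix $v$.

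\emph{Choice of a disc.} We choose $B=\{x:v(x-\rho)\ge v(e)\}$, with $\rho\in K$ and $e\in K^*$, as follows. If $l=m$, take a disc centred at $0$ containing all roots. If $l>m$, take a smallest disc containing more than $m$ roots, counted with multiplicity. Then $B$ contains at least $m$ roots, and each open subdisc of the same radius contains at most $m$.

If $l>m$ and $w\notin\Z$, the roots are permuted by a root of unity $\zeta\ne1$. As $l\le2m$, the discs $B$ and $\zeta B$ share a root, so they coincide and contain $0$. If $w\in\Z$, we may replace $Q$ by $Q-\rho P^w$, which changes neither $I_0$ nor $\omega'$. In all cases we may thus take $\rho=0$.

Choose $c_1\in K^*$ with $v(c_1)=v(c)+\sum_i\min(v(e),v(\rho_i))$. A pair of finite points $\rho,\rho'$ contributes at most $v(e)+v(\rho-\rho')$ to this sum. A pair containing $\infty$ contributes at most $v(e)$. Hence
\begin{equation}\label{c1}
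v(c_1)-m\,v(e)\le v(I_0).
\end{equation}

\emph{A log canonical model.} Write $w=b/a$ in lowest terms. For $z\in K^*$ put
\[P_1=z^aP,\qquad Q_1=z^bQ/e,\qquad f=z^{m(a+b)}F/c_1.\]
Take $v(z)$ large. Then $v(P_1),v(Q_1)\ge0$, and $f$ is a polynomial in $P_1,Q_1$ over the valuation ring of $v|_K$. Its reduction $\bar f$ is nonzero and homogeneous of degree $m(a+b)$ for the weights $a,b$. By the choice of $B$, the polynomial $\bar f(1,W)$ has degree at least $m$ and no root of multiplicity more than $m$. So all factors of $\bar f$, including $P_1$, have multiplicity at most $m$.

The pair $(\A^2,\frac1m\operatorname{div}\bar f)$ is log canonical. Indeed, on the $(a,b)$-weighted blow-up of the origin, the exceptional curve gets coefficient $1$. The components other than the axes meet it transversally at distinct smooth points. So the total boundary is toroidal, with coefficients at most $1$.

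Realize $v|_K$ by a smooth divisor $S_0$ on a smooth model $S$ of $K$. After shrinking $S$, inversion of adjunction shows that
\[\Big(S\times\A^2,\ S_0\times\A^2+\tfrac1m\operatorname{div}f\Big)\]
is log canonical near $S_0\times\A^2$, where $v$ has its centre. This means that
\[v(f)\le m\big(v(\omega_K\wedge dP_1\wedge dQ_1)-v(\omega_K)\big).\]
Substituting, we get $v(F)-m(v(\omega')-v(\omega_K))\le v(c_1)-m\,v(e)$. Now use \eqref{c1}.
\end{proof}

\begin{proof}[Proof of proposition \ref{key}]
By \eqref{base} and $v(Z)<0$, it suffices to show that
\begin{equation}\label{goal}
v(F)-m\big(v(\omega)-v(\omega_K)\big)\le\tfrac54m\,v(Z).
\end{equation}

\emph{$F$ is balanced.} Take $I,s$ from lemma \ref{lc}. First apply that lemma to the valuations of $A$ given by the prime elements of $R$. For these, $v(\omega)=v(\omega_K)$ and $v(F)\ge0$. So $I\in R$.

Next apply it to $v_0$. We have $v_0(\omega)-v_0(\omega_K)=-2$, and $v_0(F)\ge-\frac34m$ by lemma \ref{pole}. So $I$ is divisible by $Z^k$ with $k\ge\frac54ms$. For the given negative $v$ this implies $v(I)/s\le\frac54m\,v(Z)$. A third application of lemma \ref{lc} gives \eqref{goal}.

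\emph{$F$ is steep.} Take $P$ normalized and put $E=J(P,\cdot)$. Then $E^m(F)=C(P)$, where $C\in R[W]$ has degree more than $m$. Since $E(M_0)\subset Z^2M_0$, lemma \ref{pole} gives $v_0(C(P))\ge2m-\frac38m$. As $\bar P$ is nonconstant, $C$ is divisible by $Z^k$ with $k\ge\frac54m$.

Put $\rho=v(\omega_K\wedge dP)-v(\omega_K)$. We have $\omega_K\wedge dP\wedge df=E(f)\omega$. Applying \eqref{wedge} $m$ times gives
\[v(F)-m\big(v(\omega)-v(\omega_K)\big)\le v(C(P))-m\rho.\]
If $\rho\ge0$, the right side is at most $k\,v(Z)$, because $v$ is negative. Suppose $\rho<0$, and extend $v$ so that $C$ splits. For each root $\alpha$ of $C$ we have $\omega_K\wedge d(P-\alpha)=\omega_K\wedge dP$, so $v(P-\alpha)\le\rho$ by \eqref{wedge}. Hence $v(C(P))\le k\,v(Z)+\rho\deg C\le k\,v(Z)+m\rho$. In both cases \eqref{goal} follows.
\end{proof}

\subsection{Extending the character}

\begin{lemma}\label{finite}
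\begin{enumerate}
\item[(1)] For every $g\in G$ the vertex $\sigma(gF_0)$ is outer.
\item[(2)] Let $\gamma\in G$. If $F\in A$ is deeply balanced and $\gamma F$ is deep, then $\gamma\in G_R$.
\item[(3)] Let $F_1,F_2$ be proper. There are only finitely many cosets $H\gamma\subset G$ for which a boundary edge lies between $\sigma(\gamma F_1)$ and $\sigma(\gamma F_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\deg$ be the total degree on $A$. The valuation $-\deg\circ\gamma^{-1}$ is negative and nontrivial on $K$, and its value on $\omega$ is $-n$. So proposition \ref{key} gives
\begin{equation}\label{deg}
\deg F>mn\quad\text{if $\gamma F$ is deep with constant $m$.}
\end{equation}
For a coordinate pair $(P,Q)$, let $v^w$ be the monomial valuation which is trivial on $K$ and has values $-1,-w$ on $P,Q$. It is negative, it vanishes on $A\setminus\{0\}$ exactly at the elements of $R$, and $v^w(\omega)=-(1+w)$. If $F$ is balanced for $w$, then $v^w(F)/v^w(\omega)=m$. If $F$ is steep, this ratio tends to $m$ as $w\to\infty$.

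(1) Otherwise $gF_0$ is deep by lemma \ref{deep}, and $m<1$ by \eqref{deg}. But $g(\omega)\in\C^*\omega$, so $v^w(\omega)\ge v^w(gF_0)$ for all $w$. This gives $m\ge1$.

(2) Let $m,m'$ be the constants of $F,\gamma F$. Let $v=v^w$ be the valuation at which $F$ is balanced, and let $v'$ run through the valuations attached to the pair for $\gamma F$. Suppose $\gamma R\ne R$. These rings are algebraically closed in $A$ and have the same transcendence degree, so neither contains the other. Hence $v\circ\gamma^{-1}$ and all $v'\circ\gamma$ are nontrivial on $K$.

Proposition \ref{key} for $\gamma F$ and $v\circ\gamma^{-1}$ gives $v(F)<m'v(\omega)$, so $m>m'$. For $F$ and $v'\circ\gamma$ it gives $v'(\gamma F)<m\,v'(\omega)$, so $m'\ge m$. This is a contradiction.

(3) Let $\varepsilon$ be such an edge, with gate $\Pi$. Put $e_i=\deg_\Pi\gamma F_i$ and $b_i=|\beta_\varepsilon(\gamma F_i)|\le e_i$, and let $F=F_1^{b_2}F_2^{b_1}$. By lemma \ref{deep}, $\gamma F$ is deeply balanced. By \eqref{deg},
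\[b_2e_1+b_1e_2=2m<b_2\deg F_1+b_1\deg F_2.\]
So $\min(e_1,e_2)$ is bounded independently of $\gamma$. If $gF_0$ divides $F_2$, then $e_1\le e_2\deg(g^{-1}F_1)$, and symmetrically. So both $e_i$ are bounded, and only finitely many polynomials $F$ occur.

By (2), all $\gamma$ giving the same $F$ lie in one coset $G_R\gamma_0$. Write $\gamma=\gamma'\gamma_0$. Then $\gamma'$ maps one of the finitely many planes on the path from $\sigma(\gamma_0F_1)$ to $\sigma(\gamma_0F_2)$ to a gate. By lemma \ref{cosets}, this leaves finitely many cosets $H\gamma'$.
\end{proof}

\begin{proof}[Proof of theorem \ref{C}]
By lemma \ref{edge} there is a complex-valued function $\varphi$ on the boundary edges such that $\varphi(h\varepsilon)=\varphi(\varepsilon)+\chi_0(h)$ for all $h\in H$. For vertices $x,y$ put
\[\psi(x,y)=\sum\pm\varphi(\varepsilon).\]
The sum is over the boundary edges on the path from $x$ to $y$, and the sign is $+$ when the path goes from inner to outer. Let $\iota$ be the indicator function of the inner vertices. Then $\psi(x,y)+\psi(y,z)=\psi(x,z)$, and
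\begin{equation}\label{psi}
\psi(hx,hy)=\psi(x,y)+(\iota(x)-\iota(y))\chi_0(h)\qquad(h\in H).
\end{equation}

Choose a set $\mathcal S\ni1$ of representatives for $H\backslash G$. For proper $F_1,F_2$ put
\[\Psi(F_1,F_2)=\sum_{\gamma\in\mathcal S}\psi\big(\sigma(\gamma F_1),\sigma(\gamma F_2)\big).\]
This sum is finite by lemma \ref{finite}(3), and $\Psi(F_1,F_2)+\Psi(F_2,F_3)=\Psi(F_1,F_3)$. By \eqref{psi}, a term whose two vertices are outer depends only on the coset $H\gamma$. So lemma \ref{finite}(1) gives $\Psi(gF_0,gg'F_0)=\Psi(F_0,g'F_0)$. Therefore
\[\chi_1(g)=\Psi(F_0,gF_0)\]
is a homomorphism $G\to\C$.

We compute it on $u=u_\lambda$. Write $\Psi=\Psi'+\Psi''$, where $\Psi'$ collects the terms with $\gamma\in G_R$. Right multiplication by $u$ permutes the cosets in each part.

\emph{The terms with $\gamma\notin G_R$.} Choose $i,j\ge0$ such that $F=F_0\Theta^iT^j$ has the form $c(\Theta)T^m+(\text{lower powers of }T)$ with $\deg c=m$. Every product $F^a(uF)^b$, with $a,b\geq0$ not both zero, has the same form. So it is balanced for $(\Theta,T)$ and large $w$. By lemma \ref{finite}(2), its image under $\gamma$ is not deep. By lemma \ref{deep}, the vertices $\sigma(\gamma F)$ and $\sigma(\gamma uF)$ are outer, and no boundary edge lies between them. Hence $\Psi''(F,uF)=0$ and $\Psi''(uF_0,uF)=\Psi''(F_0,F)$. It follows that
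\[\Psi''(F_0,uF_0)=\Psi''(F_0,F)+\Psi''(F,uF)-\Psi''(uF_0,uF)=0.\]

\emph{The terms with $\gamma\in G_R$.} Put $x=\sigma(F_0)=\sv{X,Y}$ and $y=\sv\Theta$. Since $uy=y$, the term of $\gamma$ equals
\[\psi(\gamma x,\gamma y)-\psi(\gamma ux,\gamma uy).\]
The planes on the path from $x$ to $y$ are $\sv{X,Y}$, then $\sv{T,Y}$ if $n=3$, and the gate $\sv{\Theta,T}$. Their invariants $j$ divide $1$, $Z$ and $Z^2$ respectively. By lemma \ref{cosets}, an element of $G_R$ which maps one of them to a gate lies in $H$. So only $\gamma=1$ contributes. As $x$ is outer and $y$ is inner, \eqref{psi} gives $\chi_1(u)=\chi_0(u)=\lambda$.

Finally let $L_g$ be the diagonal map with entries $\operatorname{Jac}(g),1,\dots,1$, and put $\chi(g)=\chi_1(g)-\chi_1(L_g)$. This is a homomorphism, and $\chi(u_\lambda)=\lambda$. It vanishes on $\GL_n(\C)$, because $\textup{SL}_n(\C)$ is perfect. Hence it vanishes on $\GLIN_n(\C)$.
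\end{proof}

\begin{proof}[Proof of the ``only if'' parts of theorem \ref{B}]
By theorem \ref{C}, $\exp(\Theta D)\notin\GLIN_n(\C)$ for $n\ge3$. This gives (1). For $n\ge4$ the derivation $D=Z^2\partial_Y-q'(Y)\partial_X$ is triangular, which gives (3). Moreover $\Theta D$ is then homogeneous of degree zero when $Z_1,Z_2$ have weights $1,-1$ and the other variables have weight $0$. This gives (2).
\end{proof}

\section{Consequences for the conjectures on generators}\label{final}

As in \cite{MP}, let $\textup{GLND}_n(k)$ be generated by $\GL_n(k)$ and the exponentials of locally nilpotent derivations. Let $\textup{GLFD}_n(\C)$ be generated by the exponentials of locally finite derivations. Maubach and Poloni asked which inclusions among such groups are strict.

\begin{corollary}
Let $n\ge3$. For every field $k$ of characteristic zero, $\textup{GLND}_n(k)\not\subset\GLIN_n(k)$. In particular $\GLIN_n(\C)\subsetneq\textup{GLFD}_n(\C)$. The group of automorphisms of $\C^n$ with Jacobian one retracts onto $\{u_\lambda:\lambda\in\C\}$, so it is neither perfect nor simple.
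\end{corollary}

\begin{proof}
The map $u_1$ is defined over $\Q$. A factorization of $u_1$ into linearizable maps over $k$ would be defined over a finitely generated field, and such a field embeds in $\C$. The retraction is $g\mapsto u_{\chi(g)}$.
\end{proof}

Thus the conjecture of Maubach and Poloni, and Lewis's version for Jacobian one \cite{Le}, fail already for actions of the additive group.

\begin{remark}
The obstruction disappears when a variable $W$ is added. If $E$ is locally nilpotent on $\C^{[n]}$, then $\exp(E)$ is a commutator of $\exp(WE)$ and $W\mapsto W+1$, as in Smith's argument \cite{Sm}. So it lies in $\GLIN_{n+1}(\C)$. This is why each dimension needs its own example.
\end{remark}

The positive parts of theorem \ref{B} produce products of linearizable maps. They do not produce a single shift, and we leave the following question open.

\begin{prob}
Which of the maps $u(p,q,f)$ of section \ref{three} are shifted linearizable?
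\end{prob}

\end{document}
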